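# Affine averaging of Weyl sums: new bounds in Weyl's inequality, Hua's lemma and Waring's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We improve the exponent $1/(k(k-1))$ in Weyl's inequality for every $k\ge6$, asymptotically doubling it. We lower Hua's bound $N^{7/2+\varepsilon}$ for the sixth moment of the cubic Weyl sum to $N^{41/12+\varepsilon}$, and obtain a power saving in the asymptotic formula for eight cubes. We also reduce the number of variables needed for the asymptotic formula for higher powers. The method applies the critical Vinogradov mean value estimate to a whole orbit of the substitutions $x\mapsto r+dx$.

## 1. Introduction

Fix $k\ge3$ and put $\kappa=k(k+1)$. Write $e(z)=e^{2\pi iz}$, and let $\|z\|$ be the distance from $z$ to $\mathbb Z$. For a real polynomial $P(x)=\sum_{j\le k}\alpha_jx^j$, define its Weyl sum and its *height* by
$$S(P;N)=\sum_{1\le x\le N}e(P(x)),\qquad H(P;N)=\min_{q\in\mathbb N}\Big(q+\sum_{j=1}^kN^j\|q\alpha_j\|\Big).$$
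When $P=\alpha x^k$ we write these as $f(\alpha)$ and $H(\alpha)$. The minor arcs are $\mathfrak m=\{\alpha\in\mathbb T:H(\alpha)>N/(4k)\}$. Let $\widetilde G(k)$ be the least $s_0$ such that the Hardy–Littlewood asymptotic formula for sums of $s$ positive $k$th powers holds for all $s\ge s_0$.

Small cap decoupling for the moment curve, studied by Oh [13] and Demeter–Guth–Wang [7], is motivated by the wish to turn decoupling into better estimates for exponential sums. The Demeter–Guth–Wang conjecture on mean values over slabs was recently proved by Jeong and Oh [11]. Wooley's analogous conjecture for general sets [19] would roughly halve the moment needed in Vinogradov's argument, giving a Weyl exponent of about $2/k^2$. We reach that exponent unconditionally.

### Previous results

To my knowledge, the best known bounds were as follows.

* **Weyl's inequality.** If $(a,q)=1$ and $|\alpha_k-a/q|\le q^{-2}$, then
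$$S(P;N)\ll N^{1+\varepsilon}\big(q^{-1}+N^{-1}+qN^{-k}\big)^{\sigma}\tag{1.1}$$
with $\sigma^{-1}=\min\{2^{k-1},k(k-1)\}$. The second value follows from the mean value theorem of Bourgain–Demeter–Guth [6] and Wooley [17, 18]; see [5]. Hu [9] surveys refinements for special phases and restricted $q$. He also proves the inverse theorem for all coefficients, and the bound for small fractional parts, with the same exponent.
* **Minor arcs.** Wooley's argument [16] and the mean value theorem give $\int_{\mathfrak m}|f|^{\kappa}\ll N^{k^2-1+\varepsilon}$. This leads to the bounds of Bourgain [5] and Wooley [18] for $\widetilde G(k)$ tabulated below.
* **Cubes.** For $k=3$, Hua's lemma [10] gives $\int_0^1|f|^6\ll N^{7/2+\varepsilon}$. This exponent had not been lowered unconditionally. Vaughan [14] proved the asymptotic formula for eight cubes. His error term, and Boklan's refinement [4], save a power of a logarithm.

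### New results

**Theorem 1.** For every $k\ge3$, (1.1) holds with
$$\sigma=\frac{2k-1}{k(k+1)^2}.$$

This is an improvement for all $k\ge6$, and $\sigma\sim2/k^2$. For $k=6,7,8$, the value of $\sigma^{-1}$ falls from $30,42,56$ to less than $27,35,44$.

**Theorem 2.** Let $c_3=4/3$ and $c_k=3/2$ for $k\ge4$. Then
$$\int_{\mathfrak m}|f(\alpha)|^{k(k+1)}\,d\alpha\ll N^{k^2-c_k+\varepsilon}.$$

**Corollary 3.** (i) The equation $x_1^3+x_2^3+x_3^3=x_4^3+x_5^3+x_6^3$ has $O(N^{41/12+\varepsilon})$ solutions with $1\le x_i\le N$.

(ii) For some $\delta_0>0$, the number of representations of $n$ as a sum of eight positive cubes is
$$\frac{\Gamma(4/3)^8}{\Gamma(8/3)}\mathfrak S(n)n^{5/3}+O(n^{5/3-\delta_0}),$$
where $\mathfrak S(n)$ is the usual singular series.

(iii) $\widetilde G(k)$ satisfies the upper bounds in the last row.

| $k$ | 4 | 5 | 6 | 7 | 8 | large $k$ |
|---|---|---|---|---|---|---|
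| previous | 15 | 23 | 34 | 47 | 61 | $k^2-k+O(\sqrt k)$ |
| new | 13 | 21 | 31 | 43 | 57 | $k^2-2k+O(\sqrt k)$ |

The doubling persists when the cancellation comes from lower coefficients.

**Theorem 4.** Let $k$ be sufficiently large and put $\tau=(2-50k^{-2/3})/(k(k+1))$. Every real polynomial of degree at most $k$ satisfies
$$S(P;N)\ll N^{1-\tau}+N^{1+\varepsilon}H(P;N)^{-1/k}.$$
Moreover, if $P(0)=0$ then $\min_{1\le x\le N}\|P(x)\|\ll N^{-\tau}$.

### The method

Vinogradov's argument uses translations to turn one large Weyl sum into $N$ large sums. We use $P(r+dy)$ with $|r|\le N$, $d\asymp D$ and $y\le N/D$, which gives about $ND$ large sums. The work lies in showing that their coefficient vectors are essentially distinct, although the sums are short.

Mordell [12] used affine substitutions in this way for complete sums, and bilinear shifts are familiar from work of Vinogradov, Korobov and Burgess. The division into a mean value and a spacing problem follows Bombieri–Iwaniec [3] and Heath-Brown [8]. The case $D=1$ of Section 5 is essentially Wooley's argument [16].

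## 2. Quoted results

Implied constants may depend on $k$, $\varepsilon$ and the fixed parameters $\theta,\delta$ below. We always take $N$ large.

The mean value theorem [6, 17, 18] states that
$$\int_{\mathbb T^k}\Big|\sum_{y\le M}e(\beta_1y+\dots+\beta_ky^k)\Big|^\kappa d\beta\ll M^{\kappa/2+\varepsilon}.\tag{2.1}$$
The classical major arc approximations [15, Theorems 4.1, 4.2, 7.1–7.3] give
$$f(\alpha)\ll NH(\alpha)^{-1/k}+H(\alpha)^{1/2+\varepsilon},\tag{2.2}$$
$$S(P;N)\ll NH(P;N)^{-1/k+\varepsilon}+H(P;N).\tag{2.3}$$
For $1\le j\le k$, with $u=2^j$ [10] or $u=j(j+1)$ [5, 18],
$$\int_0^1|f|^u\ll N^{u-j+\varepsilon}.\tag{2.4}$$
Finally, Baker's inverse theorem [2, Theorem 4] implies the following. If $\ell\ge8$, $\deg P\le\ell$ and $1\le\rho\le N^{1/(2\ell^2)}$, then
$$|S(P;N)|\ge N/\rho\quad\Longrightarrow\quad H(P;N)\ll_\ell\rho^\ell N^\varepsilon.\tag{2.5}$$

## 3. Affine averaging

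Fix $0<\theta<1$ and put $M=\lfloor N^\theta\rfloor$, $D=N/M$. For $\beta\in\mathbb T^k$ let
$$K(\beta)=\max_I\frac1M\Big|\sum_{y\in I}e(\beta_1y+\dots+\beta_ky^k)\Big|,$$
where $I$ runs over subintervals of $[1,M]$. Let $\mathcal B$ be the box $\|\beta_j\|\le M^{-j}$ $(1\le j\le k)$, and $2\mathcal B$ the box with doubled sides. Thus $|\mathcal B|\asymp M^{-\kappa/2}$.

**Lemma 5.** Every finite positive measure $\nu$ on $\mathbb T^k$ satisfies
$$\int K^\kappa d\nu\ll N^\varepsilon\sup_\beta\nu(\beta+\mathcal B).$$
If $\nu$ is a probability measure, then also
$$\Big(\int K\,d\nu\Big)^\kappa\ll N^\varepsilon\,(\nu\times\nu)\{(\beta,\beta'):\beta-\beta'\in2\mathcal B\}.$$

*Proof.* Detecting $y\in I$ by a linear phase and applying Minkowski's inequality costs a factor $O(\log M)$. So (2.1) gives $\|K\|_\kappa^\kappa\ll N^\varepsilon|\mathcal B|$.

By partial summation, $K(\beta)\ll K(\beta')$ when $\beta-\beta'\in\mathcal B$. Put $w(\beta)=\nu(\beta+\mathcal B)/|\mathcal B|$. Then $\int K^p\,d\nu\ll\int K^pw\,d\beta$ for $p=1,\kappa$. The first claim follows at once. For the second, Hölder's inequality gives
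$$\Big(\int Kw\Big)^\kappa\le\|K\|_\kappa^\kappa\,\|w\|_1^{\kappa-2}\|w\|_2^2.$$
Here $\|w\|_1=1$, and $|\mathcal B|\,\|w\|_2^2$ is at most the stated probability. ∎

Let $P_{r,d}\in\mathbb T^k$ be the vector of nonconstant coefficients of $P(r+dy)$. Suppose $1\le d\le D$. Each $x\in[1,N]$ has exactly $M$ representations $x=r+dy$ with $|r|\le N$ and $1\le y\le M$. Therefore, for every class $c$ modulo $d$,
$$\Big|\sum_{\substack{1\le x\le N\\x\equiv c\ (d)}}e(P(x))\Big|\le\sum_{\substack{|r|\le N\\r\equiv c\ (d)}}K(P_{r,d}).\tag{3.1}$$

Say that $(r,d)$ and $(r',d')$ *collide* if $P_{r,d}-P_{r',d'}\in2\mathcal B$. Here always $|r|,|r'|\le N$ and $1\le d,d'\le D$. For a nonempty set $\mathcal E$ of integers in $[1,D]$, let $\Pi(\mathcal E)$ be the probability that two independent uniform integer points of $[-N,N]\times\mathcal E$ collide. Summing (3.1) over $c$, averaging over $d\in\mathcal E$ and applying Lemma 5 gives
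$$\big(|S(P;N)|/N\big)^\kappa\ll N^\varepsilon\,\Pi(\mathcal E).\tag{3.2}$$

We next choose dilations that do not create new rational approximations. Fix a small $\delta>0$ and an integer $\omega\ge k/\delta$, and put
$$L=N^{1+\delta}D,\qquad\eta=N^{-1-3\delta}D^{-1},\qquad Z=D^{1/\omega}.$$
Then $2L\eta Z^k<1$. Let $\mathcal D$ be the set of products of $\omega$ distinct primes from $(Z/2,Z]$. Its elements satisfy $D\ll d\le D$, and $|\mathcal D|\gg DN^{-\varepsilon}$.

A positive integer of size $N^{O(1)}$ has $O(1)$ prime factors in $(Z/2,Z]$. It is therefore coprime to all but $o(|\mathcal D|)$ elements of $\mathcal D$.

**Lemma 6.** Let $\alpha\in\mathbb R$ and $1\le m\le k$. Uniformly in $\alpha$, all but $o(|\mathcal D|)$ elements $d\in\mathcal D$ have the following property: for every integer $1\le q\le L$,
$$\|qd^m\alpha\|\le\eta\quad\Longrightarrow\quad\|q\alpha\|\le d^{-m}\|qd^m\alpha\|.$$

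We say that such a $d$ *lifts* $(\alpha,m)$.

*Proof.* Call a prime $p\in(Z/2,Z]$ *bad* for a real number $\xi$ if $|qp^m\xi-a|\le\eta$ for some $1\le q\le L$ and some integer $a$ with $p^m\nmid a$. The reduced denominator of $a/(qp^m)$ is then divisible by $p$.

For two bad primes $p,p'$ we have
$$|aq'p'^m-a'qp^m|\le2L\eta Z^k<1,$$
so their fractions are equal. All bad primes thus divide one positive integer of size at most $LZ^k$, and there are $O(1)$ of them.

If $p$ is not bad for $\xi$, the required implication holds with $(p,\xi)$ in place of $(d,\alpha)$. Choose distinct primes $p_1,\dots,p_\omega$ successively at random. With probability $1-o(1)$, no $p_i$ is bad for $(p_1\cdots p_{i-1})^m\alpha$. In that case the implication for $d=p_1\cdots p_\omega$ follows by removing $p_\omega,\dots,p_1$ in turn. ∎

## 4. Counting collisions

In this section $3\le t\le k$ is an integer and $3/(t+1)<\theta<1$. Since $DM^{1-t}/\eta=N^{3+3\delta}M^{-t-1}$, we may choose $\delta$ so that
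$$DM^{1-t}\le N^{-\delta}\eta.\tag{4.1}$$
In particular $NDM^{1-t}=o(1)$.

**Lemma 7.** Let $j\ge t$, and let $Q\ll ND$ be a positive integer. Suppose that $\alpha_i=a_i/Q+\gamma_i$ with $a_i\in\mathbb Z$ and $\gamma_i\ll DN^{1-i}/Q$ for $j\le i\le k$. Put
$$R(x)=\sum_{i\ge j}\frac{a_i}Qx^i,\qquad\Gamma(x)=\sum_{i\ge j}\gamma_ix^i.$$
Suppose $(r,d)$ and $(r',d')$ collide, and let $i\ge j$. Then the coefficient of $y^i$ in $R(r+dy)-R(r'+d'y)$ is an integer. The coefficient of $y^i$ in $\Gamma(r+dy)-\Gamma(r'+d'y)$ has modulus at most $2M^{-i}$.

*Proof.* Both $M^{-i}$ and the second coefficient are $O(NDM^{-i}/Q)=o(1/Q)$. The first coefficient therefore lies within $o(1/Q)$ of an integer. It belongs to $Q^{-1}\mathbb Z$, so it is an integer. The collision now gives the bound on the second. ∎

**Proposition 8.** At least one of the following holds.

(a) $(|S(P;N)|/N)^\kappa\ll N^\varepsilon(ND)^{-1}$.

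(b) There is a positive integer $Q\ll ND$ with $\|Q\alpha_j\|\ll DN^{1-j}$ for $t\le j\le k$.

*Proof.* For each $j\in[t,k]$ there is at most one rational number $a/q$ with $1\le q\le L$ and $|q\alpha_j-a|\le\eta$, because $2L\eta<1$. Call it $b_j$ if it exists. Let $\mathcal E$ consist of those $d\in\mathcal D$ that lift every $(\alpha_j,j-1)$, $t\le j\le k$, and are coprime to the denominators of the $b_j$. Then $|\mathcal E|\gg DN^{-\varepsilon}$.

Suppose first that, for each $d,d'\in\mathcal E$, all collisions between $(r,d)$ and $(r',d')$ have the same value of $rd'-r'd$. There are then $O(M\gcd(d,d'))$ such collisions. Since $\sum_{d,d'\le D}\gcd(d,d')\ll D^2\log D$, we get
$$\Pi(\mathcal E)\ll N^\varepsilon MD^2(ND)^{-2}=N^\varepsilon(ND)^{-1}.$$
So (a) follows from (3.2).

Otherwise there are $d,d'\in\mathcal E$ such that $(r_\mu,d)$ collides with $(r_\mu',d')$ for $\mu=1,2$, where
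$$h=r_2'-r_1',\qquad\Delta=(r_2-r_1)d'-hd\ne0.$$
Note that $|\Delta|\le4ND$. Put $Q_{k+1}=|\Delta|$ and $Q_j=jQ_{j+1}$. We prove by downward induction on $j\ge t$ that
$$\|Q_j\alpha_i\|\ll DN^{1-i}\qquad(j\le i\le k).\tag{4.2}$$
This is vacuous for $j=k+1$, and it gives (b) for $j=t$. Assume it for $j+1$.

For a polynomial $F$ write
$$F_\mu(y)=F(r_\mu+dy)-F(r_\mu'+d'y)=\sum_iF_{\mu,i}\,y^i,\qquad F^{[m]}=F^{(m)}/m!.$$
We have the identity
$$F_2(y)-F_1(y+h/d')=F(r_2+dy)-F(r_2-\Delta/d'+dy).$$
Define the linear functional
$$\Lambda(F)=d'(F_{2,j-1}-F_{1,j-1})-jhF_{1,j}.\tag{4.3}$$
Comparing coefficients of $y^{j-1}$ in the identity gives
$$\Lambda(F)=d'\sum_{i>j}\binom i{j-1}\Big(\frac h{d'}\Big)^{i-j+1}F_{1,i}+d'd^{j-1}\Big(F^{[j-1]}(r_2)-F^{[j-1]}\big(r_2-\tfrac\Delta{d'}\big)\Big).\tag{4.4}$$
The two collisions and (4.3) give $\|\Lambda(P)\|\ll DM^{1-j}$.

Write $P=P_0+R+\Gamma$, where $P_0=\sum_{i\le j}\alpha_ix^i$, and $R,\Gamma$ come from Lemma 7 for the degrees $i\ge j+1$ with $Q=Q_{j+1}$. We evaluate $\Lambda$ on each piece.

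First, (4.4) gives $\Lambda(P_0)=j\Delta d^{j-1}\alpha_j$.

Second, we have $h/d'\ll M$ and $|\Gamma_{1,i}|\le2M^{-i}$ for $i>j$. Also $\Gamma^{(j)}(x)\ll DN^{1-j}/|\Delta|$ for $x\ll N$. Hence (4.4) and the mean value theorem give $\Lambda(\Gamma)\ll DM^{1-j}$.

Third, let $c=Q_{j+1}/|\Delta|$, a bounded integer. We check that $c\Lambda(R)$ is $p$-integral for every prime $p$, and so is an integer.

* Suppose $p\mid d'$. By (4.1) and the induction hypothesis, the coefficients of $R$ are the numbers $b_i$. These are $p$-integral, and we use (4.3).
* Suppose $p\nmid d'$. We use (4.4), together with $R_{1,i}\in\mathbb Z$ for $i>j$ and $c\Delta R\in\mathbb Z[x]$.

Combining the three pieces gives $\|Q_jd^{j-1}\alpha_j\|\ll DM^{1-j}$. This is at most $\eta$ by (4.1), and $Q_j\le L$. Since $d$ lifts $(\alpha_j,j-1)$, we obtain $\|Q_j\alpha_j\|\ll DN^{1-j}$. This proves (4.2). ∎

### Proof of Theorem 1

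Put $\Theta=q^{-1}+N^{-1}+qN^{-k}$. We may assume $\Theta\le1$. Then $N^{-1}\le\Theta$ and $D^{-1}\le\Theta^{1-\theta}$. It suffices to prove
$$(|S(P;N)|/N)^\kappa\ll N^\varepsilon\Theta^{2-\theta}\tag{4.5}$$
for $\theta$ slightly larger than $3/(k+1)$.

Apply Proposition 8 with $t=k$. Case (a) gives (4.5). In case (b), after cancelling common factors, write $\alpha_k=a_k/Q+\gamma$ with $(a_k,Q)=1$. Put $T=1+N^k|\gamma|$, so that $QT\ll ND$. Let $\mathcal E$ consist of the $d\in\mathcal D$ coprime to $Q$. We fix $(r,d)$ and count the pairs $(r',d')$ colliding with it.

Lemma 7 gives $d'^k\equiv d^k\pmod Q$ and $|\gamma(d^k-d'^k)|\le2M^{-k}$. So $d'$ lies in $O(N^\varepsilon)$ classes modulo $Q$, and $d-d'\ll D/T$. There are $O(N^\varepsilon(1+D/(QT)))$ choices of $d'$.

Fix $d'$. If both $r'$ and $r'+h$ occur, the coefficients of $y^{k-1}$ give
$$\|khd'^{k-1}\alpha_k\|\le4M^{1-k}.$$
Both $M^{1-k}$ and $khd'^{k-1}\gamma$ are $O(TM^{1-k})=o(1/Q)$. Hence $Q\mid kh$, and then $h\ll N/T$. There are $O(1+N/(QT))$ choices of $r'$. Therefore
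$$\Pi(\mathcal E)\ll N^\varepsilon\Big(\frac1D+\frac1{QT}\Big)\Big(\frac1N+\frac1{QT}\Big).$$

Either $a_k/Q=a/q$, so that $Q=q$, or
$$1\le|Qa-qa_k|\le QT(q^{-1}+qN^{-k}).$$
In both cases $(QT)^{-1}\le\Theta$. Now (3.2) gives (4.5). ∎

## 5. The minor arc mean value

**Lemma 9.** Let $u,v$ be coprime integers with $v\ge1$. If $v\|u\zeta\|+|u|\,\|v\zeta\|<1$, then $\|\zeta\|\le\|v\zeta\|/v$.

*Proof.* Let $a,b$ be integers nearest to $u\zeta,v\zeta$. Then $|va-ub|<1$, so $va=ub$ and $v\mid b$. Finally $|\zeta-b/v|=\|v\zeta\|/v$. ∎

### Proof of Theorem 2

Take $\theta$ slightly larger than $\max\{1/2,2/k\}=2-c_k$. For small $\delta$ we have
$$D=o(M),\qquad D^2M^{2-k}=o(1),\qquad M^{1-k}\le N^{-\delta}\eta,\qquad L\le N^{c_k}.\tag{5.1}$$
The main task is to prove
$$\int_{H(\alpha)>L}|f|^\kappa\ll N^{\kappa-k+\varepsilon}(ND)^{-1}.\tag{5.2}$$

**Step 1: periodic minor arcs.** Let $C$ be a large constant, chosen in Step 3. For $d\in\mathcal D$ put
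$$E_d=\{\alpha\in\mathbb T:\ \|qd^{k-2}\alpha\|>CM^{1-k}\ \text{ for all }1\le q\le CND\}.$$
This set is invariant under translation by $1/d$.

Suppose $d$ lifts $(\alpha,k-2)$ and $\alpha\notin E_d$. Then some $q\ll ND$ has $\|q\alpha\|\ll D^{2-k}M^{1-k}=DN^{1-k}$, so $H(\alpha)\ll ND$. By Lemma 6, every $\alpha$ with $H(\alpha)>L$ therefore lies in at least half of the sets $E_d$. Thus
$$\int_{H(\alpha)>L}|f|^\kappa\le\frac2{|\mathcal D|}\sum_{d\in\mathcal D}\int_{E_d}|f|^\kappa.\tag{5.3}$$

**Step 2: orthogonality.** Fix $d$. Write $f=\sum_{g\mid d}f_g$, where $f_g$ is the sum over $x$ with $\gcd(x,d)=g$. There are $2^\omega$ terms. Let $F_c$ be the part of $f$ with $x\equiv c\pmod d$, and put $v=d/g$. Then
$$f_g(\alpha+b/v)=\sum_{\substack{c\bmod d\\\gcd(c,d)=g}}e(bc^k/v)F_c(\alpha).$$
Since $d$ is squarefree, these classes $c$ correspond bijectively to the units modulo $v$. On them, $c\mapsto c^k\bmod v$ is at most $k^\omega$-to-one. Parseval's identity and Hölder's inequality give
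$$\sum_{b\bmod v}|f_g(\alpha+b/v)|^\kappa\ll\Big(v\sum_c|F_c(\alpha)|^2\Big)^{\kappa/2}\le v^{\kappa-1}\sum_c|F_c(\alpha)|^\kappa.$$

Let $\mathbf w_{r,d}=\big(\binom kjr^{k-j}d^j\big)_{1\le j\le k}$. We integrate over $E_d$ and use its periodicity. We then apply (3.1), whose right side has $O(M)$ terms. This gives
$$\int_{E_d}|f_g|^\kappa\ll v^{\kappa-2}M^{\kappa-1}\sum_{\substack{|r|\le N\\\gcd(r,d)=g}}\int_{E_d}K(\alpha\mathbf w_{r,d})^\kappa\,d\alpha.$$
Define a measure on $\mathbb T^k$ by
$$\nu(A)=\sum_{d\in\mathcal D}\sum_{|r|\le N}\Big(\frac d{\gcd(r,d)}\Big)^{\kappa-2}\big|\{\alpha\in E_d:\alpha\mathbf w_{r,d}\in A\}\big|.$$
By (5.3) and Lemma 5,
$$\int_{H(\alpha)>L}|f|^\kappa\ll N^\varepsilon D^{-1}M^{\kappa-1}\sup_\beta\nu(\beta+\mathcal B).\tag{5.4}$$

**Step 3: a box determines $r/d$.** Suppose $\alpha\in E_d$, $\alpha'\in E_{d'}$, and that $\alpha\mathbf w_{r,d}$ and $\alpha'\mathbf w_{r',d'}$ both lie in $\beta+\mathcal B$. Write $r=gu$, $d=gv$, $r'=g'u'$, $d'=g'v'$, where $g=\gcd(r,d)$ and $g'=\gcd(r',d')$. By symmetry assume $g\le g'$. Then $|u|,|u'|\le N/g$ and $v,v'\le D/g$.

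The numbers
$$z_j=k!\big(\alpha r^{k-j}d^j-\alpha'r'^{k-j}d'^j\big)$$
satisfy $\|z_j\|\ll M^{-j}$ for $1\le j\le k$. Put
$$q=k!\,g^2(uv'-u'v),\qquad\zeta=qd^{k-2}\alpha,$$
so that $|q|\le2k!\,ND$. In the following combinations $\alpha'$ cancels:
$$v'z_{k-1}-u'z_k=v\zeta,\qquad v'z_{k-2}-u'z_{k-1}=u\zeta.$$
Hence $\|v\zeta\|\ll(D/g)M^{1-k}$ and $\|u\zeta\|\ll(D/g)M^{2-k}$. By (5.1),
$$v\|u\zeta\|+|u|\,\|v\zeta\|\ll D^2M^{2-k}=o(1).$$
Since $v\gg D/g$, Lemma 9 gives $\|qd^{k-2}\alpha\|\ll M^{1-k}$, with a constant independent of $C$. For large $C$, the definition of $E_d$ forces $q=0$. So $(u,v)=(u',v')$.

**Step 4: the contribution of one pair.** Fix $r=gu$ and $d=gv$. The set of $\alpha$ with $\alpha\mathbf w_{r,d}\in\beta+\mathcal B$ lies in a translate of $\{\xi:\xi\mathbf w_{r,d}\in2\mathcal B\}$. For $\xi$ in the latter set, put $\zeta=k!\,g^k\xi$. We claim that
$$\|u^{m-j}v^j\zeta\|\ll M^{-j}(vM)^{m-k}\qquad(1\le j\le m\le k).$$
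For $m=k$ this follows from the definition. To pass from $m$ to $m-1$, apply Lemma 9 to $\zeta'=u^{m-1-j}v^j\zeta$ for $1\le j\le m-1$. The lemma applies because
$$v\|u\zeta'\|+|u|\,\|v\zeta'\|\ll DM^{-j}=o(1).$$

The case $m=1$ says that $\|k!\,g^kv\,\xi\|\ll v^{1-k}M^{-k}$. So our set of $\alpha$ has measure $O(v^{1-k}M^{-k})$.

By Step 3, the pairs $(r,d)$ contributing to a given box are multiples of a single $(u,v)$. There are at most $D/v$ of them. Since $\kappa-k-2\ge0$ and $v\le D$,
$$\nu(\beta+\mathcal B)\ll Dv^{\kappa-k-2}M^{-k}\le D^{\kappa-1}N^{-k}.$$
Inserting this in (5.4) proves (5.2).

**Step 5: smaller heights.** The set $\{H(\alpha)\le2X\}$ has measure $O(X^2N^{-k})$. By (2.2), for fixed $p>0$,
$$\int_{X\le H(\alpha)\le2X}|f|^p\ll X^2N^{-k}\big(N^pX^{-p/k}+X^{p/2+\varepsilon}\big).\tag{5.5}$$
Take $p=\kappa$ and $N\ll X\le N^{c_k}$. The first term is $O(N^{\kappa-k-2})$. The second is $O(N^{\kappa-k-c_k+\varepsilon})$, because $c_k(3+\kappa/2)\le\kappa$.

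Sum over dyadic $X$ and add (5.2). Since $ND\asymp N^{2-\theta}$, taking $\theta$ close to $2-c_k$ completes the proof. ∎

### Proof of Corollary 3

For $k=3$ we have $\int_0^1|f|^4\ll N^{2+\varepsilon}$ and $\int_{\mathfrak m}|f|^{12}\ll N^{23/3+\varepsilon}$. Hölder's inequality gives
$$\int_{\mathfrak m}|f|^6\ll N^{41/12+\varepsilon},\qquad\int_{\mathfrak m}|f|^8\ll N^{5-1/6+\varepsilon}.$$
By (5.5), the complement of $\mathfrak m$ contributes $O(N^{3+\varepsilon})$ to the sixth moment. This proves (i).

Now let $N=\lfloor n^{1/k}\rfloor$. For $s\ge\max\{5,k+1\}$, the standard major arcs contribute the expected main term with error $O(n^{s/k-1-\delta_0})$, for some $\delta_0>0$ [15, Theorem 4.4]. Their complement lies in $\mathfrak m$. The eighth moment bound therefore proves (ii).

For (iii), interpolate between (2.4) and Theorem 2. With $s=\lambda u+(1-\lambda)\kappa$ and $0\le\lambda\le1$,
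$$\int_{\mathfrak m}|f|^s\ll N^{s-k+\lambda(k-j)-(1-\lambda)c_k+\varepsilon}.$$
Using $|f|\le N$ for larger $s$, we save a power of $N$ whenever
$$s>\kappa-\frac{c_k(\kappa-u)}{c_k+k-j}.$$
For $k=4,5,6$ take $(j,u)=(3,8)$. The thresholds are $64/5$, $144/7$ and $92/3$. For $k=7,8$ take $(j,u)=(4,16)$. The thresholds are $128/3$ and $624/11$. For large $k$ take $m=\lfloor\sqrt k\rfloor$, $j=k-m$ and $u=j(j+1)$. The threshold is
$$k^2+k-\frac{3m(2k+1-m)}{2m+3}=k^2-2k+O(\sqrt k).$$
This proves (iii). ∎

## 6. All coefficients: proof of Theorem 4

Put $\rho=N^\tau$ and $V=\rho^{k+1}\le N^{2/k}$. For a progression $I=\{c+gy:1\le y\le Y\}$, define its *bias* and its height by
$$b(I)=\frac1Y\Big|\sum_{x\in I}e(P(x))\Big|,\qquad H(I)=H\big(P(c+g\,\cdot);Y\big).$$
Call $I$ *major* if $H(I)\le V$. By (2.3),
$$b(I)\gg1/\rho\ \text{ and }\ I\text{ not major}\quad\Longrightarrow\quad H(I)\gg|I|/\rho.\tag{6.1}$$

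The bound in Theorem 4 follows from (2.3) if $[1,N]$ is major, and it is trivial if the bias of $[1,N]$ is less than $1/\rho$. We therefore assume that

> $[1,N]$ has bias at least $1/\rho$ and is not major,

and derive a contradiction. We first show that this situation is inherited by subprogressions.

**Lemma 10.** Let $g\in\mathbb N$ and $V^{10}\le X\le N/g$. There is a non-major progression in $[1,N]$ with common difference $g$, length $\asymp X$ and bias $\gg1/\rho$.

*Proof.* We pass to a residue class for each prime factor $p$ of $g$ in turn, counted with multiplicity. We then halve the progression repeatedly, regarding each halving as a step with $p=1$. Every progression met has length $\gg X$.

We show that each step has a non-major child. Its bias will be at least that of its parent if $p\le\rho^2$, and at least half of it otherwise. There are $O(1)$ steps of the second kind, so this suffices.

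Parametrize the current progression $I$ by $[1,Y]$, and let $F$ be the corresponding polynomial. Each child has the form $\{c+py\}$, with $|c|\le Y$ and length $\asymp Y/p\gg V^{10}$. If no child is major, take the one with greatest bias.

Suppose instead that a child $\{c+py\}$ is major. Substituting $y=(x-c)/p$ in its rational approximation gives
$$qF(x)=\text{constant}+G\Big(\frac{x-c}p\Big)+\sum_{j=1}^k\gamma_jx^j,\tag{6.2}$$
where $1\le q\le V$, $G\in\mathbb Z[y]$ and $\gamma_j\ll VY^{-j}$.

If $p\le\rho^2$, multiplying by $p^k$ gives $H(I)\ll p^kV\le V^3$. This contradicts (6.1). So $p>\rho^2>k$.

Choose $w\ge0$ with $p^w\le V<p^{w+1}$, and put $U(x)=p^wG((x-c)/p)$. Let $m\ge0$ be least with $p^mU\in\mathbb Z[x]$. If $m\le1$, then (6.2) gives $H(I)\ll pV^2\ll YV^{-8}$, again contradicting (6.1). So $m\ge2$.

The polynomial $p^mU$ is nonzero modulo $p$, and its coefficients of $(x-c)^i$ for $i<m$ vanish modulo $p$. Its degree modulo $p$ thus lies in $[m,k]$. Hence $\phi=(p^mU)^{[m-1]}\in\mathbb Z[x]$ is nonconstant modulo $p$.

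Consider any major child $\{c'+py\}$. Let $\lambda$ be the coefficient of $y^{m-1}$ in $F(c'+py)$. By (6.2),
$$p^wq\lambda=\phi(c')/p+O(V^2p/Y).$$
Since the child is major, $\|q'\lambda\|\ll Vp/Y$ for some $1\le q'\le V$. Let $q''$ be the part of $q'$ coprime to $p$. Then $p^wqq''/q'$ is an integer of size at most $V^2$. Therefore
$$\|q''\phi(c')/p\|\ll V^3p/Y\ll V^{-7}.$$
Allowing for all $q''\le V$, this confines $\phi(c')$ to the zero class and $O(pV^{-6})$ other classes modulo $p$. Each class arises from at most $k$ children.

The proportion of major children is thus $O(p^{-1}+V^{-6})=O(\rho^{-2})$. They contribute $o(Y/\rho)$ to the sum over $I$. So some non-major child has bias at least $b(I)/2$. ∎

**Rational structure of the top coefficients.** Put $t=\lceil k^{2/3}\rceil$ and $\theta=3/t$. We take $k$ large enough that $2t\le k$ and $t^3<\frac{17}{16}k^2$. Our assumption gives
$$(|S(P;N)|/N)^\kappa\ge N^{-2+50/t}.\tag{6.3}$$
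This excludes case (a) of Proposition 8. Hence $\alpha_j=a_j/Q+\gamma_j$ for $j\ge t$, as in Lemma 7. In particular $Q\le N^2$ and $|\gamma_j|\le N^{2-j}$.

For a prime $p$ and $j\ge t$, let $v_j(p)$ be the least $v\ge0$ such that $p^va_i/Q$ is $p$-integral for all $i\ge j$. It is nonincreasing in $j$, and $p^{v_t(p)}\mid Q$. Call $p>k$ *rigid* if $v_j(p)=v_{j+1}(p)\ge1$ for some $t\le j<2t$. Let $W$ be the product of the rigid primes.

**Rigid primes prevent collisions.** Let $\mathcal E$ consist of the $d\in\mathcal D$ coprime to $Q$, and suppose that $(r,d)$ and $(r',d')$ collide, with $d,d'\in\mathcal E$. For a rigid prime $p$, with $j$ as above, put
$$G(x)=p^{v_j(p)}\sum_{i\ge j}\frac{a_i}Qx^i=\sum_iG_ix^i.$$
This polynomial is $p$-integral, and its reduction modulo $p$ has some degree $m\ge j+1$. Lemma 7, in degrees $m$ and $m-1$, gives
$$d^m\equiv d'^m,\qquad d^{m-1}(mG_mr+G_{m-1})\equiv d'^{m-1}(mG_mr'+G_{m-1})\pmod p.$$
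Given $(r,d)$, there are at most $k$ possibilities for $(r',d')$ modulo $p$. There are thus $O(N^\varepsilon)$ possibilities modulo $W$, and
$$\Pi(\mathcal E)\ll N^\varepsilon(D^{-1}+W^{-1})^2.$$
Comparing with (3.2) and (6.3) yields $W\le N^{1-23/t}$.

**Lowering the degree.** Put $g=\prod_pp^{\lceil v_{2t}(p)/(2t)\rceil}$. A non-rigid prime $p>k$ with $v_{2t}(p)\ge1$ has $v_t(p)>t$. The product of all such primes is therefore at most $Q^{1/t}$. Hence
$$g\ll Q^{1/(2t)}Q^{1/t}W\le N^{1-20/t}.$$
Apply Lemma 10 with $X=N^{17/t}\ge V^{10}$. We obtain a non-major progression $I=\{c+gy\}$ of length $Y\asymp X$ and bias $\gg1/\rho$. Note that $|c|\le N$ and $gY\ll N^{1-3/t}$.

For $j\ge2t$, the coefficient of $y^j$ in $P(c+gy)$ differs from an integer by
$$O\big(N^2(g/N)^j\big)=O(N^{-4}Y^{-j}).$$
Deleting these terms changes the bias by $O(N^{-4})$. What remains is a polynomial of degree less than $2t$ with bias $\gg1/\rho$.

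Since $t^3<\frac{17}{16}k^2$, we have $\rho\le N^{2/k^2}=o(Y^{1/(8t^2)})$. So (2.5), with $\ell=2t$, shows that this polynomial has height $O(\rho^{2t}N^\varepsilon)$. Restoring the deleted terms gives $H(I)\ll\rho^{2t}N^\varepsilon=o(V)$. Thus $I$ is major. This contradiction proves the first assertion of Theorem 4.

**Fractional parts.** Let $P(0)=0$ and $Y=\lfloor cN^\tau\rfloor$, where $c>0$ is a small constant. Suppose $\|P(x)\|\ge1/Y$ for all $1\le x\le N$. By [1, Theorem 2.2], this implies $\sum_{m\le Y}|S(mP;N)|\ge N/6$. So $|S(mP;N)|\ge N/(6Y)$ for some $m\le Y$.

The first assertion now gives $H(mP;N)\ll Y^kN^\varepsilon$, so $H(mP;N)\le N^{1/2}$. Let $q$ attain this height and put $x=qm\le N$. Then
$$\|P(x)\|\le\sum_{j=1}^kN^{j-1}\|qm\alpha_j\|\le N^{-1/2}<1/Y,$$
a contradiction. ∎
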